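\documentclass[twoside,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\let\Im=\undefined
\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sp}{\mathbb S}

\begin{document}
\title[The sharp weight in the $L^2$ problem]{The sharp weight in the multidimensional $L^2$ problem for Schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In dimensions two and three, we prove that a decaying potential with $\int V^2|x|^{2-d}dx<\infty$ preserves the a.c. spectrum of the Laplacian, with infinite multiplicity. In the plane this holds for every $V\in L^2$. The weight is optimal: if it is multiplied by any function that tends to zero, the a.c. spectrum can disappear completely. A mixed-norm version of both statements holds in every dimension $d\ge2$.
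\end{abstract}

\section{Introduction and the main results}

This paper concerns the absolutely continuous (a.c.) spectrum of $H=-\Delta+V$ in $L^2(\R^d)$ when the decay of the real potential $V$ is measured in the mean square. On the half-line, the question was settled by Deift and Killip \cite{dk}:

{\it Every potential in $L^2(\R^+)$ preserves the a.c. spectrum $[0,\infty)$.}

No larger Lebesgue exponent has this property \cite{kls}. For $d\ge2$, consider the conditions
\begin{equation}\label{wt}
\int_{|x|>1}V^2(x)\,\frac{h(|x|)}{|x|^{d-1}}\,dx<\infty .
\end{equation}
Simon \cite[Problem 8]{sim} conjectured that $h=1$ guarantees a.c. spectrum of infinite multiplicity on $\R^+$. Becker and Yang \cite{by} recently disproved this. On the other hand, the conclusion holds for $h(r)=r^{1+\epsilon}$ by Cook's method. It remains to find the weights for which Simon's statement is true. We show that the border is $h(r)=r$, and that in dimensions two and three the borderline weight itself is sufficient.

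We call $V$ {\it decaying} if it is real, bounded, and tends to zero at infinity. We say that $H$ has {\it full a.c. spectrum} if its a.c. part has infinite multiplicity at a.e. $E>0$.

\begin{theorem}\label{t1}
{\rm(a)} Let $d=2$ or $d=3$. If $V$ is decaying and satisfies \eqref{wt} with $h(r)=r$, then $H$ has full a.c. spectrum. For $d=2$, the same is true for every real $V\in L^2(\R^2)$.

{\rm(b)} Let $d\ge2$, and let $h\ge0$ be measurable with $h(r)/r\to0$ as $r\to\infty$. Then there is a decaying $V$ which satisfies \eqref{wt} and for which $\sigma_{\rm ac}(H)=\emptyset$.
\end{theorem}

No derivative, sign or oscillation condition is imposed in (a). Both parts follow from more general statements. Write $V_r(\omega)=V(r\omega)$ for $\omega$ in the unit sphere $\Sp$, and put
\[
p:=\max\{2,d-1\},\qquad
D_r(\omega):=\Bigl(\fint_{B(\omega,r^{-1/2})}|V_r(\xi)-V_r(\omega)|^p\,d\xi\Bigr)^{1/p},
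\]
where $B(\omega,\theta)$ is the spherical cap of radius $\theta$. Notice that $\|D_r\|_p\le2\|V_r\|_p$.

\begin{theorem}\label{t2}
Let $d\ge2$. If $V$ is decaying and
\begin{equation}\label{hyp}
\int_1^\infty\bigl(\|V_r\|_p^2+r\|D_r\|_p^2\bigr)\,dr<\infty,
\end{equation}
then $H$ has full a.c. spectrum. In particular, this is so if $\int_1^\infty r\|V_r\|_p^2\,dr<\infty$.
\end{theorem}

\begin{theorem}\label{t3}
Let $d\ge2$ and let $h$ be as in Theorem \ref{t1}{\rm(b)}. There is a decaying $V$ such that $\int_1^\infty h(r)\|V_r\|_p^2\,dr<\infty$ and $\sigma_{\rm ac}(H)=\emptyset$.
\end{theorem}

\noindent{\bf Remark.} For $d=2,3$, the first term in \eqref{hyp} is exactly Simon's condition. The second term says what his conjecture lacks: the increments of $V$ over the angle $r^{-1/2}$ need the additional weight $r$. By Theorem \ref{t3}, that weight cannot be lowered. For $d\ge4$, we do not decide whether \eqref{wt} with $h(r)=r$ is sufficient by itself, since our theorem uses the $L^{d-1}$-norm on spheres.\smallskip

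The following standard lemma relates the spectral measure to the asymptotics of solutions.

\begin{lemma}\label{amp}
Let $V\in L^\infty$ and $f\in L^2$ be real and compactly supported, $k\in\C^+$, and $k^2\notin\sigma(H)$. Then $u=(H-k^2)^{-1}f$ satisfies
\begin{equation}\label{far}
u(r\omega)=\frac{e^{ikr}}{r^{(d-1)/2}}\bigl(a(\omega,k)+O(r^{-1})\bigr),\qquad
\partial_ru(r\omega)=\frac{e^{ikr}}{r^{(d-1)/2}}\bigl(ika(\omega,k)+O(r^{-1})\bigr)
\end{equation}
uniformly in $\omega$. The amplitude $a(\cdot,k)\in L^2(\Sp)$ is analytic in $k$ and extends continuously to $\R\setminus\{0\}$. If $\mu=[\langle E_H(\cdot)f_i,f_j\rangle]$ is the matrix spectral measure of $N$ such functions and $a_j$ are their amplitudes, then
\begin{equation}\label{dens}
\det\mu'(k^2)=(C_d|k|)^N\det\bigl[\langle a_i(\cdot,k),a_j(\cdot,k)\rangle\bigr],\qquad k\in\R\setminus\{0\}.
\end{equation}
\end{lemma}
\begin{proof}
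The function $u$ is the convolution of the free Green's function with the compactly supported $f-Vu$. This gives \eqref{far}, with $a$ a constant multiple of $k^{(d-3)/2}\int e^{-ik\omega\cdot y}(f-Vu)\,dy$. Continuity up to the real line is the limiting absorption principle \cite{ya2}. Green's formula in a large ball gives \eqref{dens}.
\end{proof}

\noindent{\bf Remark.} The proof of Theorem \ref{t2} follows the plan of Denisov \cite{den21}: an integral identity bounds the amplitude for complex $k$, and subharmonicity then bounds the entropy from below. The identity contains the indefinite term $(\Im k)\langle V\psi,\psi\rangle$, which confines the estimates of \cite{den21} to small $\Im k$. We compensate for this term by a factor $e^{i\Phi/(2k)}$, where $\Phi$ is a real, $k$-independent solution of an eikonal inequality. The factor is unimodular for real $k$, so the spectral density does not see it. The lower bound at an interior point comes from the upper bound for $-V$.\smallskip

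\noindent{\bf Some previous results.} See \cite{surv} for a survey. Cook's method gives wave operators if the numbers
\[
\epsilon_n:=\Bigl(\int_{2^n}^{2^{n+1}}r\|V_r\|_2^2\,dr\Bigr)^{1/2}
\]
belong to $\ell^1$. Theorem \ref{t1}(a) replaces $\ell^1$ by $\ell^2$, where the usual wave operators need not exist. Slower decay was allowed for oscillating or random potentials \cite{bou,den04,lns}, and by Perelman \cite{per} when $V$ and its derivatives in the angles are $O(|x|^{-1/2-\epsilon})$. Perelman's hypothesis implies \eqref{hyp}, and so does the Deift--Killip condition for a decaying radial potential. Operator-valued potentials of size $r^{-\gamma}$, $\gamma>2/3$, are treated in \cite{den21}. The simultaneous use of $V$ and $-V$ appears, in a different form, in the work of Damanik and Killip \cite{dak} and Safronov \cite{saf}.

The closest negative result is \cite{by}. There the spectrum is even pure point, and the potential satisfies a weighted condition stronger than Simon's. Theorem \ref{t3} says less about the spectral type, but it reaches every weight below the critical one. Focusing was used against Simon's conjecture in \cite{by}, by means of lenses; we use narrowing waveguides. The removal of a.c. spectrum by sparse reflecting layers goes back to Simon and Spencer \cite{ss}.\smallskip

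\noindent{\bf Motivation.} Here is a heuristic explanation of the weight, which is not used in the proofs. In the shell $r\sim2^n$, the potential changes the phase of an outgoing wave by about $\epsilon_n$. If the change varies on the angular scale $r^{-1/2}$, diffraction turns it into a modulation of the intensity. The intensity at infinity then resembles a Riesz product, which is nonsingular when $\sum\epsilon_n^2<\infty$. Otherwise the wave can be concentrated on a small set, where it is cheap to reflect.\smallskip

\noindent{\bf Structure of the paper.} Section 2 gives two estimates for the amplitude, and Section 3 constructs $\Phi$. Theorems \ref{t2} and \ref{t1}(a) are proved in Section 4. Section 5 proves Theorem \ref{t3}, which contains Theorem \ref{t1}(b). Two standard tools are placed in the appendices.\bigskip

\noindent{\bf Notation}\medskip

$\bullet$ $r=|x|$ and $\hat x=x/|x|$. The measure $d\omega$ on $\Sp$ has mass one, and $\|\cdot\|_p$ is the norm in $L^p(\Sp)$.

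$\bullet$ $\nabla_\Sp$ and $\Delta_\Sp$ are the gradient and Laplacian on $\Sp$, and $\nabla_\perp=r^{-1}\nabla_\Sp$.

$\bullet$ $g_B=\fint_Bg$ is the mean of $g$ over $B$.

$\bullet$ $\varkappa:=(d-1)/p\in[\frac12,1]$.

$\bullet$ $f_1\lesssim f_2$ means $f_1\le Cf_2$, and $f_1\sim f_2$ means that both $f_1\lesssim f_2$ and $f_2\lesssim f_1$. In Sections 2 and 3, $C$ depends only on $d$ unless indicated.

\section{Two a priori estimates for the amplitude}

Fix $k_0\in(0,1)$, and let
\[
\Lambda:=1+3k_0^{-2},\qquad \mathcal D:=\{k\in\C^+:k_0<|k|<k_0^{-1}\}.
\]
In Sections 2 and 3, $V$ is a Borel function which vanishes outside a shell $R_0<|x|<T$, $R_0\ge1$, and $|V|\le k_0^2/2$.

A bounded real Lipschitz function $\Phi$ is called a {\it phase} for $V$ if it vanishes for $|x|\le R_0$, the limit $\Phi_\infty(\omega)=\lim_{r\to\infty}\Phi(r\omega)$ exists for all $\omega$, and
\begin{equation}\label{ph}
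\int_\Sp\Bigl(\tfrac12|\nabla_\perp\psi|^2+\bigl(V-\partial_r\Phi-\Lambda|\nabla\Phi|^2-r^{-3/2}\bigr)|\psi|^2\Bigr)d\omega\ge0
\end{equation}
for a.e. $r>R_0$ and all $\psi\in H^1(\Sp)$.

\begin{lemma}\label{upper}
Let $\Phi$ be a phase for $V$. Suppose $(1+|y|)^4\le R_0$, and let $f$ be supported in $|x-y|\le1$ with $\|f\|_{L^2}=1$. Then
\[
\bigl\|e^{ik\omega\cdot y+i\Phi_\infty(\omega)/(2k)}a(\omega,k)\bigr\|_2^2\le\frac{C_{k_0}}{\Im k},\qquad k\in\overline{\mathcal D}\cap\C^+.
\]
\end{lemma}
\begin{proof}
Put $\rho=|x-y|$, $\Theta=k\rho-\Phi/(2k)$, $\psi=e^{-i\Theta}u$, $\Omega=|e^{-i\Theta}|^2$, and $j=\Im(\bar\psi\nabla\psi)$. Since $\bar u\Omega=\bar\psi e^{-i\Theta}$ and $|\nabla\rho|=1$, we have
\begin{align*}
P:&=\nabla u\cdot\nabla(\bar u\Omega)+(V-k^2)|u|^2\Omega\\
&=|\nabla\psi|^2+(V-\nabla\rho\cdot\nabla\Phi)|\psi|^2+2k\nabla\rho\cdot j-\frac{\nabla\Phi\cdot j}{k}+\frac{|\nabla\Phi|^2}{4k^2}|\psi|^2 .
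\end{align*}
Multiply the equation $(H-k^2)u=f$ by $k^{-1}\bar u\Omega$, integrate over $|x|<L$, and take the imaginary part:
\begin{equation}\label{id}
-\int_{|x|<L}\Im\frac Pk+\Im\frac1k\int_{|x|=L}(\partial_ru)\,\bar u\Omega=-\Im\frac1k\int f\bar u\Omega .
\end{equation}
Let $\beta=\Im k/|k|^2$. Then $-\Im k^{-1}=\beta$ and $|\Im k^{-n}|\le n|k|^{1-n}\beta$. Hence,
\begin{align*}
-\beta^{-1}\Im\frac Pk&\ge|\nabla\psi|^2+(V-\nabla\rho\cdot\nabla\Phi)|\psi|^2-\frac{2}{k_0}|\nabla\Phi||\psi||\nabla\psi|-\frac{3}{4k_0^2}|\nabla\Phi|^2|\psi|^2\\
&\ge\tfrac12|\nabla\psi|^2+\bigl(V-\nabla\rho\cdot\nabla\Phi-3k_0^{-2}|\nabla\Phi|^2\bigr)|\psi|^2 .
\end{align*}
For $r<R_0$, this is nonnegative. For $r>R_0$, we have $|\nabla\rho-\hat x|\le2|y|/r$, so
\[
\nabla\rho\cdot\nabla\Phi\le\partial_r\Phi+|\nabla\Phi|^2+r^{-3/2}.
\]
By \eqref{ph}, the first term in \eqref{id} is therefore nonnegative.

By \eqref{far} and $\rho=r-\omega\cdot y+O(r^{-1})$, the second term in \eqref{id} converges, as $L\to\infty$, to a positive constant $C_d$ times the quantity we need to estimate. On the support of $f$, we have $\Omega\le e^{2/k_0}$. Finally, $\sigma(H)\subset[-k_0^2/2,\infty)$ gives $\|u\|_{L^2}\le C_{k_0}/\Im k$.
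\end{proof}

\begin{lemma}\label{conv}
Let $f\ge0$, and let $a^+,a^-,a^0$ be the amplitudes at $k=i$ for the potentials $V,-V,0$. They are nonnegative, and $a^+a^-\ge(a^0)^2$.
\end{lemma}
\begin{proof}
If $X_t$ is the Brownian motion generated by $\Delta$, the Feynman--Kac formula gives
\[
u^\pm(x)=\int_0^\infty e^{-t}\,\mathbb E_x\Bigl[e^{\mp\int_0^tV(X_s)ds}f(X_t)\Bigr]dt .
\]
Thus $u^+u^-\ge(u^0)^2$ by the Cauchy--Schwarz inequality. Now use \eqref{far}.
\end{proof}

\section{Construction of the phase}

Let $w_r:=D_r+r^{-1/2}|V_r|$, and suppose that
\begin{equation}\label{small}
\|V\|_{L^\infty}+R_0^{-1/2}+\int_{R_0}^Tr\|w_r\|_p^2\,dr\le\epsilon<1 .
\end{equation}
The goal of this section is the following result. No constant in it depends on $T$.

\begin{lemma}\label{phase}
If $\epsilon\le\epsilon_0(d,k_0)$, then $V$ and $-V$ have phases $\Phi^+$ and $\Phi^-$ such that $\Phi^+_\infty+\Phi^-_\infty\ge-2$ on a set $G\subset\Sp$ with $|\Sp\setminus G|\lesssim\sqrt\epsilon$.
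\end{lemma}

Define
\[
m(r,\omega):=r\Bigl(\fint_{B(\omega,r^{-1/2})}w_r^p\Bigr)^{2/p},\qquad
\widetilde m(r,\omega):=r^{-3/2}\int_0^rs^{1/2}m(s,\omega)\,ds,
\]
with $m=0$ for $r\le R_0$, and let
\[
M(r\omega):=\min\{m,\epsilon\}+\widetilde m+r^{-3/2}\chi_{r>R_0}.
\]
Since $m\lesssim r^{1+\varkappa}\|w_r\|_p^2$ and $\varkappa\le1$, condition \eqref{small} gives $\widetilde m\lesssim\epsilon$. So,
\begin{equation}\label{supM}
0\le M\lesssim\epsilon .
\end{equation}
We first integrate an angular average of $V$ along rays, with an error controlled by $M$.

\begin{lemma}\label{aver}
There is a bounded Lipschitz $\Phi_1$, equal to zero for $r\le R_0$ and independent of $r$ for $r\ge T$, such that $|\nabla\Phi_1|^2\lesssim M$ and
\begin{equation}\label{av}
\Bigl|\int_\Sp(V-\partial_r\Phi_1)|\psi|^2d\omega\Bigr|\le\int_\Sp\bigl(\tfrac12|\nabla_\perp\psi|^2+CM|\psi|^2\bigr)d\omega
\end{equation}
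for a.e. $r$ and all $\psi\in H^1(\Sp)$.
\end{lemma}
\begin{proof}
Let $\theta=r^{-1/2}/6$, and let $\mathcal A$ be the operator of averaging over the caps of radius $\theta$. Put
\[
\overline V_r=\mathcal A^2V_r,\qquad \Phi_1(r\omega)=\int_0^r\overline V_s(\omega)\,ds .
\]
If $B$ is a cap with radius in $[\theta,3\theta]$ and $\omega\in B$, then $B\subset B(\omega,r^{-1/2})$, and these two caps have comparable measures. Hence,
\begin{equation}\label{osc}
\Bigl(\fint_B|V_r-(V_r)_B|^p\Bigr)^{1/p}\lesssim\Bigl(\fint_BD_r^p\Bigr)^{1/p}\lesssim r^{-1/2}m(r,\omega)^{1/2},\qquad\omega\in B .
\end{equation}
The kernel of $\mathcal A^2$ is $O(\theta^{1-d})$, has Lipschitz constant $O(\theta^{-d})$, vanishes at distances above $2\theta$, and reproduces constants. Therefore, $|\overline V_r|^2\lesssim\min\{m,\epsilon\}$ and, by \eqref{osc}, $|\nabla_\Sp\overline V_r|\lesssim m^{1/2}$. By the Cauchy--Schwarz inequality,
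\[
|\nabla_\perp\Phi_1|^2\lesssim r^{-2}\Bigl(\int_0^rm(s,\omega)^{1/2}ds\Bigr)^2\le2\widetilde m .
\]
This proves the gradient bound.

Let $g=|\psi|^2$. Writing $B=B(\xi,\theta)$, we have
\[
\int_\Sp(V_r-\overline V_r)g\,d\omega=\int_\Sp\Bigl(\fint_B\bigl(V_r-(V_r)_B\bigr)(g-g_B)\Bigr)d\xi .
\]
Since $p\ge d-1$, the Sobolev--Poincar\'e inequality gives, for the dual exponent $p'$,
\[
\Bigl(\fint_B|g-g_B|^{p'}\Bigr)^{1/p'}\lesssim\theta\fint_B|\nabla_\Sp g|\lesssim r^{1/2}\fint_B|\psi||\nabla_\perp\psi| .
\]
By \eqref{osc}, the modulus of the inner average is at most $\frac12\fint_B|\nabla_\perp\psi|^2+C(\inf_Bm)\fint_Bg$. It is also at most $2\epsilon\fint_Bg$. Take the better of the two bounds and integrate in $\xi$ to obtain \eqref{av}.
\end{proof}

The function $M$ has a small integral along most rays. The next lemma shows that a path ending in a typical direction cannot collect much more without becoming longer. For a rectifiable path $\Gamma$ from $x$ to $y$, define its {\it excess} by
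\[
X(\Gamma):={\rm length}(\Gamma)-(|y|-|x|).
\]
The excess is nonnegative and additive under concatenation.

\begin{lemma}\label{paths}
There is $G\subset\Sp$ with $|\Sp\setminus G|\lesssim\sqrt\epsilon$ such that every rectifiable path $\Gamma$ from $0$ to $L\omega$, with $L>0$ and $\omega\in G$, satisfies
\[
\int_\Gamma M\,ds\lesssim\sqrt\epsilon\,(1+X(\Gamma)).
\]
For arbitrary $\omega\in\Sp$, one has $\int_\Gamma M\,ds\le C_T+C\epsilon X(\Gamma)$.
\end{lemma}
\begin{proof}
{\it Choice of $G$.} For $A\subset\Sp$ and $n\ge0$, let
\[
\nu_n(A)=\int_{2^n}^{2^{n+1}}r\|w_r\|^2_{L^p(A)}\,dr,\qquad\nu=\sum_n\nu_n .
\]
Then $\nu(\Sp)\le\epsilon$. Let $G$ consist of those $\omega$ for which
\begin{equation}\label{good}
\sum_n2^{n\varkappa}\nu_n\bigl(B(\omega,2^{1-n/2})\bigr)\le\sqrt\epsilon
\qquad\text{and}\qquad
\nu(B(\omega,\theta))\le\sqrt\epsilon\,\theta^{2\varkappa}\quad\text{for all }\theta>0 .
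\end{equation}
By Jensen's inequality, $\int_\Sp\|w_r\|^2_{L^p(B(\omega,\theta))}d\omega\lesssim\theta^{2\varkappa}\|w_r\|_p^2$. So the sum in \eqref{good} has mean $O(\epsilon)$, and the first condition fails on a set of measure $O(\sqrt\epsilon)$.

If disjoint caps $B_j$ of radii $\theta_j$ violate the second condition, then Minkowski's inequality gives
\[
\sum_j\theta_j^{d-1}\le\epsilon^{-p/4}\sum_j\nu(B_j)^{p/2}\le\epsilon^{-p/4}\nu(\Sp)^{p/2}\le\sqrt\epsilon .
\]
The bound on $|\Sp\setminus G|$ now follows from Vitali's covering lemma.\smallskip

{\it Reduction to a radial integral.} Write $X=X(\Gamma)$. For $0<r\le L$, let $r\xi(r)$ be the point where $\Gamma$ first meets the sphere of radius $r$. Parametrize $\Gamma$ by arclength $t$. The function $\varrho(t)=\min\{L,\max_{t'\le t}|\Gamma(t')|\}$ satisfies $0\le\varrho'\le1$ and $\int(1-\varrho')dt=X$. Hence, by \eqref{supM},
\begin{equation}\label{rad}
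\int_\Gamma M\,ds\le\int_0^LM(r\xi(r))\,dr+C\epsilon X .
\end{equation}
Since $m$ is bounded and vanishes for $r\ge T$, the function $\sup_\xi M(r\xi)$ is integrable in $r$. This gives the last assertion of the lemma.\smallskip

{\it Angular deviation.} We can assume $L>1$. For $1\le2^n\le L$, set $\theta_n=\sup_{2^n\le r\le L}\dist(\xi(r),\omega)$. We claim that
\begin{equation}\label{dev}
\sum_n2^n\theta_n^2\lesssim X .
\end{equation}
Cut $\Gamma$ at the points $2^n\xi(2^n)$, and let $X_n$ be the excess of the piece that starts at $2^n\xi(2^n)$. The last piece ends at $L\omega$. If $x$ and $y$ lie on the $n$-th piece and $|x|,|y|\in[2^n,2^{n+1}]$, then
\[
X_n\ge|x-y|-\bigl||x|-|y|\bigr|\ge\frac{|x||y||\hat x-\hat y|^2}{2|x-y|}\gtrsim2^n\dist(\hat x,\hat y)^2 .
\]
Consequently, $2^{n/2}\theta_n\lesssim\sum_{j\ge n}2^{(n-j)/2}X_j^{1/2}$. Since $\sum X_j\le X$, Young's inequality gives \eqref{dev}.\smallskip

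{\it Conclusion.} For $2^n\le s<2^{n+1}$, let $m^*(s)=\sup\{m(s,\xi):\dist(\xi,\omega)\le\theta_n\}$. Then $m(s,\xi(r))\le m^*(s)$ whenever $s\le r\le L$. By Fubini's theorem,
\begin{align*}
\int_0^LM(r\xi(r))\,dr&\le3\int_1^Lm^*(s)\,ds+2\epsilon\\
&\lesssim\epsilon+\sum_n2^{n\varkappa}\nu_n\bigl(B(\omega,2\max\{\theta_n,2^{-n/2}\})\bigr).
\end{align*}
Let $\omega\in G$. The terms with $\theta_n\le2^{-n/2}$ contribute at most $\sqrt\epsilon$, by the first condition in \eqref{good}. By the second condition, each remaining term is
\[
\lesssim\sqrt\epsilon\,(2^n\theta_n^2)^\varkappa\le\sqrt\epsilon\,2^n\theta_n^2 .
\]
It remains to apply \eqref{dev} and \eqref{rad}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{phase}]
Let $K=C_1\Lambda$, where $C_1$ is a large constant depending on $d$. For small $\epsilon$, we have $8\Lambda KM\le\frac12$. Consider the distance of Agmon type \cite{ag}
\[
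\varrho(x):=\inf_\Gamma\int_\Gamma(1-8\Lambda KM)\,ds,
\]
where the infimum is over rectifiable paths from $0$ to $x$. It is $1$-Lipschitz. Comparing its values along line segments in a countable dense set of directions, we get $|\nabla\varrho|\le1-8\Lambda KM$ a.e. Define
\[
\Phi_2(x):=\frac{|x|-\varrho(x)}{4\Lambda}=\frac1{4\Lambda}\sup_\Gamma\Bigl(8\Lambda K\int_\Gamma M\,ds-X(\Gamma)\Bigr).
\]
Then, almost everywhere,
\begin{equation}\label{eik}
\partial_r\Phi_2-2\Lambda|\nabla\Phi_2|^2=\frac{1-|\nabla\varrho|^2}{8\Lambda}\ge KM .
\end{equation}
The function $\Phi_2$ is nondecreasing along rays. It vanishes for $r\le R_0$, because $M$ does. If $\epsilon$ is small, Lemma \ref{paths} shows that $\Phi_2$ is bounded and that $\Phi_2(L\omega)\le1$ for all $L$ and all $\omega\in G$.

Put $\Phi^\pm=\pm\Phi_1-\Phi_2$. By \eqref{eik},
\[
\pm V-\partial_r\Phi^\pm-\Lambda|\nabla\Phi^\pm|^2\ge\pm(V-\partial_r\Phi_1)+KM-2\Lambda|\nabla\Phi_1|^2 .
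\]
If $C_1$ is large enough, Lemma \ref{aver} gives \eqref{ph} for $\pm V$. Finally, $\Phi^++\Phi^-=-2\Phi_2$.
\end{proof}

\section{Subharmonicity and the proof of the positive results}

\begin{proof}[Proof of Theorem \ref{t2}]
Fix $k_0\in(0,1)$ and $N\in\mathbb N$. It is enough to show that the a.c. multiplicity is at least $N$ a.e. on $(k_0^2,k_0^{-2})$.

By Birman's theorem \cite[Theorem XI.10]{rs}, a bounded compactly supported change of $V$ leaves the a.c. part of $H$ unitarily equivalent to itself. So we may replace $V$ by $V\chi_{r>R_0}$, with $R_0$ as large as we wish. By \eqref{hyp}, the truncations $V^T=V\chi_{R_0<r<T}$ satisfy \eqref{small} with an $\epsilon$ which does not depend on $T$ and tends to zero as $R_0\to\infty$. Let $\Phi^\pm$ and $G$ be given by Lemma \ref{phase} for $V^T$.

Choose distinct points $\omega_1,\dots,\omega_N\in\Sp$, caps $B_i$ centered at them, and $\gamma>0$ such that
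\begin{equation}\label{sep}
\xi\cdot\omega_i\ge\xi\cdot\omega_j+\gamma\qquad\text{for }\xi\in B_i,\ j\ne i .
\end{equation}
Take a radial $f\ge0$ supported in the unit ball, with $\|f\|_{L^2}=1$, and let $f_j=f(\cdot-b\omega_j)$. We will choose $b$ first, and then $R_0\ge(1+b)^4$. Let $a_j^\pm$ be the amplitude of $f_j$ for the potential $\pm V^T$. Define
\[
\widetilde a_j(\omega,k):=e^{i\Phi_\infty^+(\omega)/(2k)}a_j^+(\omega,k),\qquad
F_T(k):=\log\det\bigl[\langle\widetilde a_i(\cdot,k),\widetilde a_j(\cdot,k)\rangle\bigr].
\]
The determinant is the squared norm of the analytic function $\widetilde a_1\wedge\dots\wedge\widetilde a_N$. Thus, $F_T$ is subharmonic in $\mathcal D$ and upper semicontinuous in $\overline{\mathcal D}$.\smallskip

{\it Lower bound at $k=i$.} The free amplitude of $f_j$ at $k=i$ is $c_0e^{b\omega\cdot\omega_j}$, where $c_0>0$ depends only on $f$. Set
\[
g_j^\pm(\omega)=e^{-b\omega\cdot\omega_j+\Phi^\pm_\infty(\omega)/2}a_j^\pm(\omega,i)\ge0 .
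\]
By Lemma \ref{upper}, $\|g_j^\pm\|_2\le C_{k_0}$. By Lemmas \ref{conv} and \ref{phase}, $g_j^+g_j^-\ge c_0^2/e$ on $G$.

Chebyshev's inequality gives a number $K$, independent of $b$, $R_0$ and $T$, such that all $g_j^\pm$ are at most $K$ outside a set of measure $\frac14\min|B_i|$. For large $R_0$, we also have $|\Sp\setminus G|\le\frac14\min|B_i|$. So there are sets $A_i\subset B_i$, with $|A_i|\ge|B_i|/2$, on which
\[
c\le g_j^+\le K\quad\text{for all }j,\qquad c:=c_0^2/(eK).
\]
Fix $b$ so that $NKe^{-\gamma b}\le c/2$, and then fix $R_0$.

Let $\xi_l\in A_l$. In the matrix $[\widetilde a_j(\xi_l,i)]=[g_j^+(\xi_l)e^{b\xi_l\cdot\omega_j}]$, divide the $l$-th row by $e^{b\xi_l\cdot\omega_l}$. The diagonal entries are then at least $c$. By \eqref{sep}, the other entries of each row add up to at most $c/2$. Hence $|\det[\widetilde a_j(\xi_l,i)]|\ge(ce^{-b}/2)^N$, and
\begin{equation}\label{low}
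e^{F_T(i)}=\frac1{N!}\int_{\Sp^N}\bigl|\det[\widetilde a_j(\xi_l,i)]\bigr|^2d\xi_1\dots d\xi_N\ge c'>0
\end{equation}
uniformly in $T$.\smallskip

{\it Passage to the real line.} On the two arcs of $\partial\mathcal D$, Lemma \ref{upper} and Hadamard's inequality give
\[
F_T(k)\le C+N\log(1/\Im k).
\]
For real $k$, the factor $e^{i\Phi^+_\infty/(2k)}$ is unimodular. By \eqref{dens}, $F_T(k)=\log\det\mu_T'(k^2)+O(1)$ on the real part of $\partial\mathcal D$, where $\mu_T$ is the matrix spectral measure of $f_1,\dots,f_N$ for $-\Delta+V^T$. Notice that ${\rm tr}\,\mu_T(\R)=N$.

The harmonic measure $\varpi$ of $\mathcal D$ at the point $i$ has a bounded density. So $\int\max\{F_T,0\}\,d\varpi\le C$ uniformly in $T$. The mean-value inequality and \eqref{low} now give $\int|F_T|\,d\varpi\le C$. The density of $\varpi$ is bounded below on compact subsets of $(k_0,k_0^{-1})$. Therefore,
\[
\inf_T\int_J\log\det\mu_T'(E)\,dE>-\infty
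\]
for every compact interval $J\subset(k_0^2,k_0^{-2})$.

Since $V^T\to V$ uniformly, $\mu_T$ converges weakly to the matrix spectral measure $\mu$ of $f_1,\dots,f_N$ for $H$. By Lemma \ref{semi}, $\mu'(E)$ has rank $N$ for a.e. $E\in J$. This proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}{\rm(a)}]
For $d=2,3$, we have $p=2$, so the first statement is a case of Theorem \ref{t2}.

Let $V\in L^2(\R^2)$. Choose a bounded positive function $\eta$ which tends to zero so slowly that $\int V^2/\eta<\infty$. Then $V_1=V\chi_{|V|\le\eta}$ is decaying and square integrable, and $V-V_1\in L^1\cap L^2$. Both $H$ and $H_1=-\Delta+V_1$ have domain $H^2(\R^2)$, and $|V-V_1|^{1/2}(1-\Delta)^{-1}$ is Hilbert--Schmidt. So $(H-i)^{-1}-(H_1-i)^{-1}$ is trace class. By the Kuroda--Birman theorem \cite[Theorem XI.9]{rs}, $H$ and $H_1$ have unitarily equivalent a.c. parts.
\end{proof}

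\section{Mirrors and the proof of the negative result}

We write $U(r)=r^{(d-1)/2}u(r\,\cdot)\in L^2(\Sp)$. In this representation, $-\Delta$ becomes
\[
\mathcal L=-\partial_r^2+r^{-2}(c_d-\Delta_\Sp),\qquad c_d=(d-1)(d-3)/4 .
\]
Fix a real orthonormal basis of spherical harmonics $Y$, with $-\Delta_\Sp Y=\nu_Y^2Y$. Put $y_Y=\langle U,Y\rangle$, and call $J_Y=\Im(\overline{y_Y}\,y_Y')$ the {\it flux} in the mode $Y$. The next lemma gives a potential of small weighted norm that almost stops the flux in finitely many modes.

\begin{lemma}\label{mirror}
Let $q$ be a bounded real periodic function, and let a compact interval $I\subset(0,\infty)$ lie in a spectral gap of $-\partial^2+q$ on $\R$. Let $\mathcal Y$ be a finite set of harmonics, and let $\delta,R_*>0$. There are $R_1>R>R_*$ and a real $W$, supported in $R\le r\le R_1$, such that
\[
\|W\|_{L^\infty}\le\|q\|_{L^\infty}+\delta,\qquad\int h(r)\|W_r\|_p^2\,dr\le\delta,
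\]
and the following holds. For each $Y\in\mathcal Y$, there are finitely many functions $e_i(r,\omega)$ with $\sum_i\int_R^{R_1}\|e_i(r)\|_2\,dr\le\delta$ such that
\begin{equation}\label{flux}
|J_Y(R)|\le\bigl(|y_Y(R)|+|y_Y'(R)|\bigr)\sum_i\int_R^{R_1}|\langle U(r),e_i(r)\rangle|\,dr
\end{equation}
for every $E\in I$ and every $H^2$ solution of $(\mathcal L+W-E)U=0$ in $R<r<R_1$.
\end{lemma}
\begin{proof}
We construct a real approximate solution that starts in the mode $Y$, splits into narrowing beams, and is reflected by $q$. The parameters $\epsilon$, $\tau$, $R$, $R_1\ge10R$ will be fixed in this order; the first two are small and the last two are large. Implicit constants may depend on $d,q,I,\mathcal Y,\epsilon$, but not on $\tau,R,R_1$.\smallskip

{\it The beams.} Let $\alpha=(\tau/R)^{1/2}$. Choose finitely many disjoint closed caps $B_j$, with centers $\omega_j$ and radii in $[c(\epsilon)\alpha,\alpha]$, whose total measure is at least $1-\epsilon$. To do this, cover most of $\Sp$ by disjoint, almost isometric charts, cut them into cubes of side $\alpha$, and copy into each cube a fixed finite ball packing that almost fills the unit cube, slightly shrinking the balls.

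For $R\le r\le R_1$, let $t=\max\{R,\min\{r,R_1-r\}\}$. Then
\begin{equation}\label{tint}
\int_R^{R_1}(t/R)^{-1-c}\,dr\le C_cR\qquad\text{for every }c>0 .
\end{equation}
By smoothing $(R/r)(t/R)^{2/5}$ on the scale $t$, we get a function $\beta(r)\in(0,1]$ which equals $1$ on $[R,2R]$, is constant on $[R_1-R,R_1]$, and satisfies
\[
r\beta\sim R\,(t/R)^{2/5},\qquad|\partial_r^i\log\beta|\lesssim t^{-i},\quad i=1,2,3 .
\]
Put $A=\beta^{d-1}$ and $\ell=\alpha\beta r$. Thus, $\ell^2\sim\tau R\,(t/R)^{4/5}$.

Take a smooth $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1-\epsilon]$ and to $0$ on $[1,\infty)$. Let $s(\theta)$ be the measure of a cap of radius $\theta$, and let $\theta_j=\dist(\omega,\omega_j)$. Define
\[
\chi_j=\chi\Bigl(\frac{s(\theta_j)}{A|B_j|}\Bigr),\qquad
\phi_j=A^{-1/2}\chi_j^{42},\qquad
\sigma_j=r^2\,\frac{A'}{A}\int_0^{\theta_j}\frac{s(\theta)}{s'(\theta)}\,d\theta .
\]
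The functions $\phi_j$ have disjoint supports of total measure at most $A$, and of radii $O(\ell/r)$. On $B_j$, we have $\Delta_\Sp\sigma_j=r^2A'/A$. Also,
\[
\partial_r\phi_j=-\frac{A'}{A}\Bigl(\frac12\phi_j+\frac{s}{s'}\,\partial_{\theta_j}\phi_j\Bigr).
\]
These two identities give the transport equation
\begin{equation}\label{tr}
2\partial_r\phi_j+r^{-2}\bigl(2\nabla_\Sp\phi_j\cdot\nabla_\Sp\sigma_j+\phi_j\Delta_\Sp\sigma_j\bigr)=0 .
\end{equation}
On the support of $\phi_j$, for $i=0,1,2$,
\begin{equation}\label{sizes}
|\partial_r^i\phi_j|\lesssim A^{-1/2}t^{-i},\qquad
|\partial_r^i\sigma_j|\lesssim\tau(t/R)^{-1/5}t^{-i},\qquad
r^{-2}|\Delta_\Sp\phi_j|\lesssim\ell^{-2}A^{-1/2}\chi_j^{40}.
\end{equation}

{\it The potential.} Let $\eta=\tau(t/R)^{-1/100}$. Define $W=W_1+W_2$ for $R\le r\le R_1$ by
\[
W_1=\frac{\Delta_\Sp\phi_j}{r^2\phi_j}\ \text{ where }\chi_j>\eta,\qquad
W_2=q(r-R_1+R)\ \text{ where }\chi_j>0\text{ and }r\ge R_1-R,
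\]
each function being zero elsewhere. By \eqref{sizes}, $|W_1|\lesssim\ell^{-2}\eta^{-2}\le C_\tau/R$. Since $A^{2/p}=\beta^{2\varkappa}\le\beta$, we have
\[
r\|W_1(r,\cdot)\|_p^2\lesssim r\beta\,\ell^{-4}\eta^{-4}\le C_\tau R^{-1}(t/R)^{-29/25},\qquad
r\|W_2(r,\cdot)\|_p^2\lesssim R\,\chi_{r\ge R_1-R}.
\]
By \eqref{tint},
\begin{equation}\label{cost}
\int h(r)\|W_r\|_p^2\,dr\le C_\tau\sup_{r\ge R}\frac{h(r)}r+CR^2\sup_{r\ge R_1-R}\frac{h(r)}r .
\end{equation}

{\it The approximate solution.} For $E\in I$, let $y$ be the real solution of
\[
-y''+q(r-R_1+R)\chi_{r\ge R_1-R}\,y=Ey
\]
that decays at $+\infty$, normalized by $y(R)^2+y'(R)^2=1$. By Floquet theory, uniformly in $E\in I$, the sum $|y|+|y'|$ is $O(1)$ on $[R,R_1]$ and $O(e^{-cR})$ on $[R_1-1,R_1]$. Set
\[
\phi=\sum_jY(\omega_j)\phi_j,\qquad\phi^\sharp=\sum_jY(\omega_j)\sigma_j\phi_j,\qquad Z_0=\phi\,y+\phi^\sharp y' .
\]
Notice that $\phi$ is independent of $r$, and $\phi^\sharp=0$, on $[R,2R]$ and on $[R_1-R,R_1]$. Let $\mathcal R_j=W_1\phi_j-r^{-2}\Delta_\Sp\phi_j$. By \eqref{tr}, the term $-2y'\partial_r\phi$ cancels when we apply the operator to $Z_0$, and we obtain
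\begin{align*}
(\mathcal L+W-E)Z_0={}&y\Bigl(-\partial_r^2\phi+\frac{c_d}{r^2}\phi+\sum_jY(\omega_j)\mathcal R_j\Bigr)+2Ey\,\partial_r\phi^\sharp\\
&+y'\Bigl(-\partial_r^2\phi^\sharp+\frac{c_d}{r^2}\phi^\sharp+\sum_jY(\omega_j)\sigma_j\mathcal R_j\Bigr).
\end{align*}
The coefficients $y$, $2Ey$, $y'$ are bounded, and the three functions they multiply do not depend on $E$. Since $|\mathcal R_j|\lesssim\ell^{-2}A^{-1/2}\eta^{40}$, the norms of these functions in $L^2(\Sp)$ are
\[
\lesssim t^{-2}+\tau R^{-1}(t/R)^{-6/5}.
\]
By \eqref{tint}, their integrals in $r$ are $O(\tau+R^{-1})$.

It remains to adjust $Z_0$ at the two ends. Let $\zeta$ be smooth, with $\zeta=1$ near $0$ and $\zeta=0$ near $1$. Define
\[
Z=\begin{cases}
y\,\bigl(\phi+\zeta(r-R)(Y-\phi)\bigr),&R\le r\le R+1,\\
Z_0,&R+1\le r\le R_1-1,\\
\zeta(r-R_1+1)\,y\,\phi,&R_1-1\le r\le R_1 .
\end{cases}
\]
On $[R,R+1]$, we have $\|Y-\phi\|_2\le C_Y(\sqrt\epsilon+\alpha)$, with $C_Y$ independent of $\epsilon$. On the same interval, $r^{-2}\Delta_\Sp(Y-\phi)$ and $W_1(Y-\phi)$ have norms at most $C_\tau/R$. Altogether,
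\[
(\mathcal L+W-E)Z=\sum_ib_i(E,r)\,e_i(r,\omega),\qquad|b_i|\le1,
\]
where the finitely many $e_i$ do not depend on $E$, and
\begin{equation}\label{err}
\sum_i\int_R^{R_1}\|e_i(r)\|_2\,dr\le C_{I,Y}\sqrt\epsilon+C_\epsilon\tau+C_{\epsilon,\tau}R^{-1/2}.
\end{equation}
Choosing $\epsilon,\tau,R,R_1$ in turn, we make \eqref{cost}, \eqref{err} and $\|W_1\|_{L^\infty}$ smaller than $\delta$.

Finally, $Z=yY$ near $r=R$, and $Z=0$ near $r=R_1$. Green's formula gives
\[
|yy_Y'-y'y_Y|(R)\le\sum_i\int_R^{R_1}|\langle U(r),e_i(r)\rangle|\,dr .
\]
At $r=R$, the real vectors $(y,y')$ and $(-y',y)$ form an orthonormal basis. If $z_1,z_2$ are the coordinates of $(y_Y,y_Y')$ in this basis, then $z_2=yy_Y'-y'y_Y$ and $J_Y=\Im(\bar z_1z_2)$. This proves \eqref{flux}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
For every $k>0$ and all small $\eta>0$, the point $k^2$ lies in an open gap of $-\partial^2+\eta\cos(2kr)$. By compactness, there is a sequence of pairs $(q_n,I_n)$ as in Lemma \ref{mirror} such that $|q_n|\le1$, $\|q_n\|_{L^\infty}\to0$, and every $E>0$ belongs to infinitely many $I_n$.

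We will take $V=\sum_nW^{(n)}$, where the $W^{(n)}$ are given by Lemma \ref{mirror} for $(q_n,I_n)$, with $\delta_n\le2^{-n}$, and are supported in disjoint shells going to infinity. Such a $V$ is decaying, satisfies the required weighted bound, and has $|V|\le2$.

Suppose $W^{(1)},\dots,W^{(n-1)}$ have been chosen and are supported in $r<\rho$, where $\rho=\rho_n\ge n$. We will have $V=0$ for $\rho<r<R$, with $R>\rho+4$. If $U$ solves the homogeneous equation in this shell, then
\[
y_Y''=\bigl(r^{-2}(c_d+\nu_Y^2)-E\bigr)y_Y
\]
there, so each $J_Y$ is constant.

For large $\nu_Y$, the coefficient in this equation is comparable to $\nu_Y^2$ on $[\rho,\rho+3]$, uniformly in $E\in I_n$. Hence $|y_Y|''\ge c\nu_Y^2|y_Y|$. By the maximum principle, $|y_Y|\le Ce^{-c'\nu_Y}\int_\rho^{\rho+3}|y_Y|$ on $[\rho+\frac43,\rho+\frac53]$. The equation gives the same bound for $|y_Y'|$, with an extra factor $\nu_Y^2$. Thus, for all but finitely many $Y$,
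\begin{equation}\label{high}
|J_Y|^{1/2}\le\kappa_Y\int_\rho^{\rho+3}|y_Y|\,dr,\qquad\text{where }\sum_Y\kappa_Y<\infty .
\end{equation}
The numbers $\kappa_Y$ depend only on $\rho$ and $I_n$.

Let $K_n=2^nC_{I_n}$, with $C_{I_n}$ from Lemma \ref{weak}. Choose a finite set $\mathcal Y_n$ such that \eqref{high} holds outside it and $3K_n\sum_{Y\notin\mathcal Y_n}\kappa_Y\le2^{-n}$. Take $R_*>\rho+4$ so large that $|c_d+\nu_Y^2|\le(R_*-1)^2$ for $Y\in\mathcal Y_n$. For these $Y$, the equation gives
\[
|y_Y(R)|+|y_Y'(R)|\le C_n'\int_{R-1}^R|y_Y|\,dr\qquad\text{whenever }R>R_*,
\]
with $C_n'$ depending only on $I_n$. Finally, choose $\delta_n\le2^{-n}$ so that $C_n'(K_n\#\mathcal Y_n)^2\delta_n\le2^{-n}$, and take $W^{(n)}$ from Lemma \ref{mirror}. This completes the construction.

Let $f$ have compact support and norm one, and let $u=(H-E-i0)^{-1}f$. For large $n$, the support of $f$ lies in $r<\rho_n$. By Green's formula, the density $\mu_f'(E)=\pi^{-1}\Im\langle u,f\rangle$ of its spectral measure is then a fixed multiple of $\sum_YJ_Y$. Apply Lemma \ref{weak} three times. Outside a subset of $I_n$ of measure $3\cdot2^{-n}$, we get
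\begin{gather*}
\sum_{Y\notin\mathcal Y_n}\kappa_Y\int_\rho^{\rho+3}|y_Y|\le2^{-n},\qquad
\sum_{Y\in\mathcal Y_n}\int_{R-1}^R|y_Y|\le K_n\#\mathcal Y_n,\\
\sum_{Y\in\mathcal Y_n}\sum_i\int_R^{R_1}|\langle U,e_i\rangle|\le K_n\delta_n\#\mathcal Y_n .
\end{gather*}
For such $E$, the bounds \eqref{high} and \eqref{flux} give $\sum_Y|J_Y|\le2^{1-n}$. By the Borel--Cantelli lemma, $\mu_f'(E)=0$ for a.e. $E>0$. The functions $f$ span a dense set, and the negative spectrum is discrete. Hence, $\sigma_{\rm ac}(H)=\emptyset$.
\end{proof}

\section{Appendix 1: semicontinuity of the entropy}

The following is a version of the semicontinuity used by Killip and Simon \cite[Section 5]{ks}.

\begin{lemma}\label{semi}
Let $\mu_T$ be nonnegative $N\times N$ matrix measures on $\R$, with bounded total mass, which converge weakly to $\mu$. If $J$ is a compact interval and $\inf_T\int_J\log\det\mu_T'>-\infty$, then $\det\mu'>0$ a.e. on $J$.
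\end{lemma}
\begin{proof}
Divide $J$ into $2^n$ equal closed intervals $\Delta$, and let $\mu^{(n)}$ be the step function equal to $\mu(\Delta)/|\Delta|$ on $\Delta$. Since $\log\det$ is concave and monotone,
\[
\int_\Delta\log\det\mu_T'\le|\Delta|\log\det\bigl(\mu_T(\Delta)/|\Delta|\bigr).
\]
Every limit point of $\mu_T(\Delta)$ is at most $\mu(\Delta)$. Hence $\int_J\log\det\mu^{(n)}\ge-C$ for all $n$. The positive part of $\log\det\mu^{(n)}$ is at most $N\,{\rm tr}\,\mu^{(n)}$, whose integral is bounded. So the integrals of the negative parts are bounded too. Since $\mu^{(n)}\to\mu'$ a.e., Fatou's lemma completes the proof.
\end{proof}

\section{Appendix 2: rough bounds on the resolvent}

We use two known facts. If $\mathfrak m$ is a Hilbert space valued measure of finite variation, then its Cauchy transform has boundary values a.e., and their norm exceeds $\lambda$ on a set of measure at most $C\|\mathfrak m\|/\lambda$; see \cite[Chapter II]{st} and \cite[Section 6.1]{ya1}. If $V$ and the set $J$ are bounded, then $\chi_{|x|<L}E_H(J)$ is Hilbert--Schmidt.

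\begin{lemma}\label{weak}
Let $|V|\le2$, $\|f\|_{L^2}=1$, and let $I$ be a compact interval. For a.e. $E$, the limit $u=(H-E-i0)^{-1}f$ exists in $H^2_{\rm loc}$. Suppose the countably many functions $g_i(r,\omega)$ are supported in a common compact subset of $\{r\ge1\}$, and $\sum_i\int\|g_i(r)\|_2\,dr\le1$. Then
\[
\Bigl|\Bigl\{E\in I:\sum_i\int|\langle U(r),g_i(r)\rangle|\,dr>\lambda\Bigr\}\Bigr|\le\frac{C_I}\lambda,
\]
where $C_I$ depends only on $I$ and $d$.
\end{lemma}
\begin{proof}
Let $J$ be the $1$-neighborhood of $I$. The part of $(H-z)^{-1}f$ with spectrum outside $J$ is analytic near $I$, and is bounded in $H^2$ by $C_I$ for $z\in I$.

If $\mathcal KE_H(J)$ is Hilbert--Schmidt, then the measure $\Delta\mapsto\mathcal KE_H(\Delta\cap J)f$ has variation at most $\|\mathcal KE_H(J)\|_{\rm HS}$, by the Cauchy--Schwarz inequality. Taking $\mathcal K=\chi_{|x|<L}$ and using elliptic regularity, we get the first claim.

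For the second claim, give the pairs $(i,r)$ the measure $\|g_i(r)\|_2\,dr$, whose mass is at most one. Let
\[
(\mathcal Ku)(i,r)=\langle U(r),g_i(r)\rangle/\|g_i(r)\|_2 .
\]
By the trace inequality, these functionals are uniformly bounded on $H^1(\R^d)$. So $\mathcal K$ has Hilbert--Schmidt norm $O(1)$ as an operator on $H^1$, and $\|\mathcal KE_H(J)\|_{\rm HS}\le C_I$. The sum in the statement is at most $\|\mathcal Ku\|$, and the weak-type inequality applies.
\end{proof}

\end{document}
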